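\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cT{\mathcal T}
\newcommand\cW{\mathcal W}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\cZ{\mathcal Z}
\newcommand\eps{\varepsilon}
\newcommand\one{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Maximal averages over analytic families of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which compact real analytic families of hypersurfaces, depending on the point and on any number of parameters, have a maximal operator that is bounded on $L^p$ for some finite $p$. This happens exactly when no rescaling limit of the family admits Nikodym sets. For plane curves this was conjectured by Chang, Chen, Guo, Shen, Yang and Zahl.

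The proof combines a local smoothing estimate without loss, derived from an entropy bound for tangencies, with the geometry of subanalytic sets.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to decide whether the maximal operator of a real analytic family of hypersurfaces, subject to no curvature condition, is bounded on some $L^p$ with $p<\infty$.

Since the work of Stein and Wainger \cite{SW}, a central question about kernels concentrated on submanifolds has been which geometric properties produce $L^p$ bounds. The theory is well developed when one submanifold is attached to each point: see \cite{CNSW}, \cite{SS} and, for product kernels adapted to a curve, the papers of Secco \cite{Se} and of Casarino, Ciatti and Secco \cite{CCS}. When the submanifold may be chosen from a family, the bounds can fail altogether. They hold for spheres and circles centred at the point \cite{St}, \cite{B}, but fail for lines through the point, because of Nikodym sets.

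Cinematic curvature is a sufficient condition \cite{So}, \cite{Z}, \cite{CGY}. A necessary and sufficient condition was found by Chen and Guo \cite{CG} for translation invariant analytic families of plane curves with one parameter. Recently Chang, Chen, Guo, Shen, Yang and Zahl \cite{CCGSYZ} determined which analytic families of plane curves admit Nikodym sets. They noted that the absence of such sets does not imply a maximal inequality, and posed the problem of characterizing boundedness. They conjectured \cite[\S1.2]{CCGSYZ} that the operator is unbounded precisely when Nikodym sets appear, possibly after a rescaling limit. Here we prove this conjecture, for hypersurfaces in every dimension.

Let $U=[0,1]^m$, and denote points of $U\times\RR$ by $(t,y)$. Let $W\subset\RR^{d_1}\times\RR^{d_2}$ be a bounded subanalytic set, for instance a box, and let $\gamma(x,v,t)$ be real valued and analytic near $\overline W\times U$. Set
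$$
Af(h)=\int_U f(t,h(t))\,dt,\qquad
\cM f(x)=\sup_{v:\,(x,v)\in W}A|f|\big(\gamma(x,v,\cdot)\big),
$$
with $\sup\emptyset=0$. We regard hypersurfaces as points of $C(U)$, with the uniform norm $\|\cdot\|$ and closed balls $B(h,r)$. Let $\cF$ be the closure of the set of all the functions $\gamma(x,v,\cdot)$, and $\cF_x$ the closure of the set of those with a given $x$. Let $\cT$ be the closure of the cone $\{c(h-h'):c\in\RR,\ h,h'\in\cF\}$. We shall see that its unit ball $\cT_1$ is compact, and that its nonzero elements vanish to order at most some $k\geq1$. The integer $k$, fixed in Lemma \ref{contact}, is called the \emph{order of contact}.

The model example, taken from \cite{CG}, \cite{CCGSYZ}, is
$$
\gamma(x,v,t)=x_2+v(t-x_1)+v^2(t-x_1)^2.
$$
It has no Nikodym sets, but under vertical magnification it tends to the family of lines through $x$. In \cite{CCGSYZ} rescaling limits are described by means of this example. We make the notion precise as follows.

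\begin{definition}
For $h\in\cF$ and $\rho>0$ put $S_x^{h,\rho}=\rho^{-1}(\cF_x-h)\cap\cT_1$. Let $\Lambda_{h,\rho}$ be the image of $\rho^{-1}dx$ under $x\mapsto S_x^{h,\rho}$, regarded as a measure on the space of nonempty closed subsets of $\cT_1$ with the Hausdorff metric. A \emph{rescaling limit} is a weak limit $\Lambda$ of measures $0\le\Lambda_n\le\Lambda_{h_n,\rho_n}$ of bounded mass.

A null set $E\subset U\times\RR$ is an \emph{$\alpha$-Nikodym set} for $\Lambda$ if the sets $S$ containing some $g$ with $A\one_E(g)>\alpha$ do not form a $\Lambda$-null set. For $\alpha=0$ we simply say \emph{Nikodym set}.
\end{definition}

It turns out that only two elementary configurations need to be excluded.

\begin{definition}\label{obstructions}
The family \emph{focuses} if there is no constant $C$ such that
\begin{equation}\label{growth}
|\{x:\dist(h,\cF_x)\le r\}|\le Cr\qquad(h\in\cF,\ r>0).
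\end{equation}
It \emph{degenerates to lines} if there is $\theta>0$ with the following property. For every $\eta>0$ there are $h\in\cF$, $\rho>0$ and a two-dimensional subspace $\Pi\subset\cT$ such that, for all $x$ in a set of measure at least $\theta\rho$, the $\eta$-neighbourhood of $S_x^{h,\rho}$ contains a segment of $\Pi$ of length $\theta$.
\end{definition}

Our main result reads as follows.

\begin{theorem}\label{main}
There is $p_0=p_0(m,k)<\infty$, with $p_0(1,k)=k+1$, such that the following conditions are equivalent.
\begin{itemize}
\item[(a)] $\cM$ is bounded from $L^p(U\times\RR)$ to $L^p(\RR^{d_1})$ for some $p<\infty$.
\item[(b)] The same holds for every $p>p_0$.
\item[(c)] For some $\alpha\in(0,1)$ one has $|\{\cM\one_E>\alpha\}|\le C|E|$ for all Borel sets $E$.
\item[(d)] No rescaling limit has a Nikodym set.
\item[(e)] The family neither focuses nor degenerates to lines.
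\end{itemize}
\end{theorem}

The substantial implication is (e)$\Rightarrow$(b). Under a cinematic curvature condition, the part of $\cM$ at frequency $\lambda$ decays like a power of $\lambda$, and local smoothing estimates with a loss $\lambda^\eps$ suffice. Under (e) there may be no decay at all. We therefore prove an estimate without loss, which uses only the finite order of contact (Proposition \ref{large}). For spheres in dimension at least four, estimates of this kind are due to Heo, Nazarov and Seeger \cite{HNS}. Ours rests on a bound for tangencies, which in turn comes from the $L^p$-improving property of curves in space. We then sum over the frequencies by induction on the dimension of subsets of $\cF$. The geometry needed for this induction is developed in Section 2.

In the last section we show how (e) is checked in practice, and indicate what remains open.

The letters $C,c,\eps$ stand for positive constants that may change at each occurrence. Unless otherwise stated, they may depend on the family.

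\section{Subanalytic functions and the distribution of the hypersurfaces}

We begin with a consequence of Noetherianity, of a kind familiar from the theory of Bautin ideals.

\begin{lemma}\label{contact}
There are an integer $k\ge1$ and a closed cube $U^*$, containing $U$ in its interior, such that every $g=h-h'$ with $h,h'\in\cF$ satisfies
\begin{equation}\label{type}
\|g\|_{C^l(U^*)}\le C_l\max_{|\alpha|\le k}|\partial^\alpha g(t)|\le C_l'\|g\|\qquad(t\in U^*,\ l\ge0).
\end{equation}
\end{lemma}

\begin{proof}
Choose $U^*$ so that $\gamma$ is analytic near $\overline W\times U^*$, and expand
$$
G=\gamma(w,t+\tau)-\gamma(w',t+\tau)=\sum_\alpha c_\alpha(w,w',t)\tau^\alpha.
$$
At a given point of $\overline W\times\overline W\times U^*$, the ideal generated by the germs $c_\alpha$ is generated by finitely many of them. By Krull's intersection theorem, $G$ is a combination of these with analytic coefficients. Compactness now gives $k$ and $\eps$ such that $|g(t+\tau)|\le C\max_{|\alpha|\le k}|\partial^\alpha g(t)|$ for $t\in U^*$ and complex $|\tau|\le\eps$. Cauchy's estimates, along a chain of balls, yield the first inequality. The second follows from the first and from $\|g\|_{C^k(U)}^2\le C\|g\|\,\|g\|_{C^{2k}(U)}$.
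\end{proof}

Thus $\cT_1$ is compact and (\ref{type}) holds on $\cT$. There is a finite set $\Theta$ of unit vectors such that
\begin{equation}\label{directions}
\max_{e\in\Theta,\ 0\le j\le k}|\partial_e^jg(t)|\ge c\|g\|\qquad(g\in\cT,\ t\in U^*).
\end{equation}
The one-dimensional sublevel set estimate, applied on small cubes, then gives
\begin{equation}\label{sublevel}
|\{t\in U:|g(t)|<\eta\|g\|\}|\le C\eta^{1/k}\qquad(g\in\cT).
\end{equation}
A Lipschitz map from a cube to $C(U)$ with increments in $\cT$ is differentiable almost everywhere, and its differential takes values in $\cT$. To see this, apply Rademacher's theorem for a countable dense set of $t$, and use the compactness of $\cT_1$.

\subsubsection*{Subanalytic functions}
From now on subanalytic means globally subanalytic. We use the following standard facts \cite{DM}. The class is stable under first order definitions, in particular under suprema, closures and derivatives, and a family of nonempty sets has a subanalytic selection. In a subanalytic family the number of connected components is bounded, and functions of one variable are $C^1$ and monotone on boundedly many pieces. One has $\dim(\overline Y\setminus Y)<\dim Y$. A subanalytic function of $\tau$ which tends to $0$ as $\tau\to0^+$ is $O(\tau^\eps)$.

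We also use the preparation theorem \cite{P}, \cite{LR}. If $g(x,y)\ge0$ is subanalytic on $\RR^n\times\RR$, there is a finite partition into subanalytic graphs and bands between graphs such that, on each band, either $g=0$ or
\begin{equation}\label{preparation}
C^{-1}g\le a(x)|y-\xi(x)|^\beta\le Cg,\qquad y\ne\xi(x),
\end{equation}
with $a,\xi$ subanalytic and $\beta$ rational.

Let $E$ range in a subanalytic family of subsets of a cube of $\RR^j$, and let $\pi_i$ delete the $i$-th coordinate. Thickening $E$ by $\tau$ in the $i$-th direction adds at most $C\tau|\pi_iE|$ to its measure. By iteration, as in \cite{Dav},
\begin{equation}\label{tube}
|E+[-\tau,\tau]^j|\le|E|+C\tau\sum_i|\pi_iE|+C\tau^2\qquad(0<\tau\le1).
\end{equation}
We give $\RR^j$ the maximum norm and write $Q(u,s)$ for its closed balls.

\begin{lemma}\label{harnack}
Let $g_z$ be a subanalytic family of positive functions on $\RR^j$. There are a constant $C$ and a subanalytic family of closed sets $\Sigma_z$ of dimension less than $j$ such that $\sup g_z\le C\inf g_z$ on $Q(u,\rho)$ whenever $Q(u,3\rho)\cap\Sigma_z=\emptyset$.
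\end{lemma}

\begin{proof}
Prepare $g$ with respect to each $u_i$ in turn, and let $\Sigma_z$ be the union of the boundaries of the fibres of all the pieces. A cube $Q(u,3\rho)$ missing $\Sigma_z$ lies in one band for each $i$. On a segment of $Q(u,\rho)$ parallel to the $i$-th axis, $|u_i-\xi|$ then varies by a factor of at most $2$.
\end{proof}

Volumes need not be subanalytic, since logarithms occur \cite{CLR}. The next lemma, proved by the integration method of that paper, is a substitute.

\begin{lemma}\label{volume}
Let $g(z,x)\ge0$ be subanalytic, and suppose that $G(z)=\int_{\RR^n}g(z,x)\,dx$ is bounded. Then $G_*\le G\le CG_*^\eps$ for some subanalytic $G_*\geq0$.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Integrate (\ref{preparation}) in $x_n$, discarding the subanalytic set, with null fibres, where the integral diverges. We find that $G$ is comparable to a finite sum of terms $\int a\log b\,dx'$, with $a\ge0$ and $b\ge e$ subanalytic. For one such term, put
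$$
H(z,\lambda)=\int a\,\one_{\{b\ge\lambda\}}\,dx'\le\frac{C}{1+\log\lambda},\qquad\lambda\ge1.
$$
By induction $H_*\le H\le CH_*^\eps$. The subanalytic function $\sup_zH_*(z,\lambda)$ tends to $0$ at infinity, so $H(z,\lambda)\le C\lambda^{-\eps}$ with a smaller $\eps$. Since $H$ decreases in $\lambda$,
$$
H(z,1)\le\int a\log b\,dx'=\int_1^\infty H(z,\lambda)\frac{d\lambda}\lambda\le CH(z,1)^{1/2}.
$$
We take for $G_*$ a small multiple of the sum of the functions $H_*(z,1)$.
\end{proof}

\subsubsection*{Hypersurfaces close to a sheet}
Let $Jh\in\RR^N$ be the $k$-jet of $h$ at $0$. By (\ref{type}), $J$ is bi-Lipschitz on $\cF$, and it identifies $\cF$ with a compact subanalytic set. The function $\dist(h,\cF_x)$ is subanalytic where it is finite.

A \emph{sheet} of dimension $j$ is a subanalytic map $\Phi:\Omega\to\cF$, with $\Omega\subset\RR^j$ open and bounded, such that $J\Phi(u)=(u,\phi(u))$ up to a permutation of coordinates, where $\phi$ is $C^1$ with bounded derivative. Thus $\|\Phi(u)-\Phi(u')\|\ge c|u-u'|$, and $\Phi$ is uniformly Lipschitz on convex subsets of $\Omega$. Every subanalytic subset of $\cF$ of dimension $j\ge1$ is the union of a set of smaller dimension and of the images of finitely many sheets. (Split the regular part according to the coordinate projection of largest Jacobian, and apply cell decomposition.)

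Fix a sheet of dimension $j\ge2$, assume (e), and for $Q(u,s)\subset\Omega$ put
$$
\nu(u,r,s)=\big|\{x:\dist(\Phi(u'),\cF_x)\le r\text{ for some }u'\in Q(u,s)\}\big|.
$$
This increases with $r$ and $s$. By (\ref{growth}) the function
$$
G(u,s,\tau)=s^{-1}\nu(u,\tau s,s),\qquad0<\tau\le1,\quad Q(u,s/\tau)\subset\Omega,
$$
is bounded. We shall show that it is small away from a set of smaller dimension.

\begin{lemma}\label{average}
As $\tau\to0$, the infimum of $G(u,\tau\rho,\tau)$ over $u\in Q(u_0,\rho)$ tends to $0$, uniformly for $Q(u_0,2\rho)\subset\Omega$.
\end{lemma}

\begin{proof}
Suppose that the infimum is at least $\theta>0$ along a sequence $u_n,\rho_n$, $\tau_n\to0$. The constants below may depend on $\theta$. Put $dm_n=\rho_n^{-1}dx$ and
$$
E_x=\{w\in[-2,2]^j:\dist(\Phi(u_n+\rho_nw),\cF_x)\le\tau_n^2\rho_n\}.
$$
By (\ref{growth}), for each cube $q$ of side $\sigma\ge\tau_n^2$,
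\begin{equation}\label{hit}
m_n\{x:E_x\cap q\ne\emptyset\}\le C\sigma.
\end{equation}
In particular $m_n\{E_x\ne\emptyset\}\le C$ and $\int|E_x|\,dm_n\le C\tau_n^2$. Our assumption gives $\int|E_x+[-\tau_n,\tau_n]^j|\,dm_n\ge\theta\tau_n$. By (\ref{tube}), $\int|\pi_iE_x|\,dm_n\ge c$ for some $i$ when $n$ is large. Fubini's theorem then provides a two-dimensional coordinate section $S\cong[-2,2]^2$, with coordinates $(a,b)$, such that the projections $I_x$ of $E_x\cap S$ to the $a$-axis satisfy $\int|I_x|\,dm_n\ge c$.

Let $\psi_x(a)=\min\{b:(a,b)\in E_x\cap S\}$. Up to finitely many points, $I_x$ consists of boundedly many intervals on which $\psi_x$ and $\psi_x'$ are monotone. Hence $\int|\psi_x'|\le C$. After shortening these intervals we may assume $|\psi_x'|\le C$, while still $\int|I_x|\,dm_n\ge c$.

Fix $\eta>0$ and divide $S$ into squares of side $\sigma$. Call $a$ \emph{good} for $x$ if $[a,a+\sigma]$ lies in one of the intervals and $\psi_x'$ oscillates by at most $\eta$ there. The remaining points of $I_x$ have measure at most $C\sigma/\eta$. For a square $q$, let $X_q$ be the set of $x$ with $(a,\psi_x(a))\in q$ for some good $a$. If $\tau_n^2\le\sigma\le c\eta$, then $\sum_qm_n(X_q)\ge c/\sigma$. By (\ref{hit}), at least $c_1\sigma^{-2}$ squares satisfy $m_n(X_q)\ge c\sigma$. Here $c_1$ and $c$ do not depend on $\eta$.

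A subsequence of the maps $\rho_n^{-1}(\Phi(u_n+\rho_nw)-\Phi(u_n))$, $w\in S$, converges uniformly to a bi-Lipschitz map $\Phi_\infty$ with increments in $\cT$. By Egorov's theorem, if $\sigma$ is small, all but $c_1\sigma^{-2}/2$ squares contain a point $w_0$ at which $\Phi_\infty$ has a differential $D$ and
$$
\|\Phi_\infty(w)-\Phi_\infty(w_0)-D(w-w_0)\|\le\eta\sigma\qquad(w\in S,\ |w-w_0|\le C\sigma).
$$
The range $\Pi$ of $D$ is a plane contained in $\cT$.

Fix such a $\sigma$, take $n$ large, and choose a square $q$ with both properties. Put $h=\Phi(u_n+\rho_nw_0)$ and $\rho=C\sigma\rho_n$, with $C$ large. Then $|X_q|\ge c\rho$. For $x\in X_q$, the map $w\mapsto(\rho_n/\rho)D(w-w_0)$ takes the chord of the graph of $\psi_x$ over $[a,a+\sigma]$ to a segment of $\Pi$ of length at least $c$, lying within $C\eta$ of $S_x^{h,\rho}$. As $\eta$ is arbitrary, the family degenerates to lines, contrary to (e).
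\end{proof}

\begin{proposition}\label{decay}
Assume {\rm(e)}. For every sheet of dimension $j\ge2$ there is an open dense subanalytic set $\Omega'\subset\Omega$ such that
$$
\nu(u,\tau s,s)\le C\tau^\eps s\qquad\text{if }0<\tau\le1\text{ and }Q(u,6s/\tau)\subset\Omega'.
$$
\end{proposition}

\begin{proof}
Let $G_*$ be given by Lemma \ref{volume}. The function $\sup_{u_0,\rho}\inf_uG_*(u,\tau\rho,\tau)$ is subanalytic and tends to $0$ with $\tau$. So there are $C_1$ and a rational $\beta>0$ such that
\begin{equation}\label{power}
\inf_{u\in Q(u_0,\rho)}G(u,\tau\rho,\tau)\le C_1\tau^\beta\qquad\text{if }Q(u_0,2\rho)\subset\Omega.
\end{equation}
Given $\lambda>0$, call $(s,\tau)$ \emph{heavy} at $u$ if $G_*(u,s,\tau)\ge\lambda\tau^\beta$. Let $\Omega_\lambda$ be the set of points having a heavy pair, and let $\sigma(u)$ be the infimum of $s/\tau$ over these pairs. Given also $\kappa>0$, select a heavy pair $(s(u),\tau(u))$ for each $u\in\Omega_\lambda$, subanalytically in $(u,\lambda,\kappa)$, so that
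$$
s(u)/\tau(u)\le2\sigma(u)\ \text{ if }\sigma(u)>0,\qquad s(u)/\tau(u)\le\kappa\ \text{ if }\sigma(u)=0.
$$
Extend both functions by $1$. Lemma \ref{harnack}, applied to both, gives sets $\Sigma_{\lambda,\kappa}$ and a constant $C_2$ independent of $\lambda,\kappa$. We add $\partial\Omega_\lambda$ to $\Sigma_{\lambda,\kappa}$.

We claim that, if $\lambda$ is large enough, then for all $\kappa$
\begin{equation}\label{near}
\dist(u_0,\Sigma_{\lambda,\kappa})\le3\rho,\qquad\text{where }u_0\in\Omega_\lambda,\quad\rho=s(u_0)/\tau(u_0).
\end{equation}
Otherwise $Q(u_0,3\rho)\subset\Omega_\lambda$. Put $\tau_1=C_2\tau(u_0)$ and $s_1=\tau_1\rho$. Since $G_*$ is bounded, $\tau_1\le1$ for large $\lambda$. For every $u\in Q(u_0,\rho)$ we have $s(u)\le s_1$ and $\tau(u)\le\tau_1$, so that
$$
\nu(u,\tau_1s_1,s_1)\ge\lambda\tau(u)^\beta s(u)\ge\lambda C_2^{-2-2\beta}\tau_1^\beta s_1.
$$
For large $\lambda$ this contradicts (\ref{power}). We fix such a $\lambda$.

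By (\ref{near}) and (\ref{tube}), the set $\{\sigma=0\}$ has measure $O(\kappa)$ for every small $\kappa$. Hence its dimension is less than $j$. Let $\Omega'$ be $\Omega$ with the closure of this set and $\Sigma_{\lambda,1}$ removed. By (\ref{near}), a heavy pair at $u\in\Omega'$ satisfies $6s/\tau\ge\dist(u,\Sigma_{\lambda,1})$. The pairs in the statement are therefore not heavy, and for them $G\le C(\lambda\tau^\beta)^\eps$.
\end{proof}

\section{Some preliminary results}

\subsubsection*{Construction of Nikodym sets}
The next lemma is the Venetian blind construction \cite{Da}, \cite{F}.

\begin{lemma}\label{blind}
Let $F_0$ be a segment in the $(a,b)$-plane with slope in $[-T,T]$. Every neighbourhood of $F_0$ contains a compact set $F$ with the following properties. It meets each line $a=a_0+\mu b$, $|\mu|\le1/(2T)$, that meets $F_0$, and $\{b+\tau a:(a,b)\in F\}$ is null for every $|\tau|\le T$.
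\end{lemma}

\begin{proof}
Such a line meets the segment with centre $(a_1,b_1)$, slope $\beta$ and horizontal length $\lambda$ if and only if $|a_0+\mu b_1-a_1|\le\lambda(1-\mu\beta)/2$. It still does so if we change $\beta$ within $[-T,T]$ by at most $T/n$ and multiply $\lambda$ by $1+1/n$. If we first cut the segment into short pieces, the new segments lie as close to the old one as we wish.

In at most $4n$ such steps the slope sweeps $[-T,T]$, while the total horizontal length grows by a factor of at most $e^4$. At a stage with slope $\beta$, a small closed neighbourhood of the set has image of measure $O(1/n)$ under $b+\tau a$, for all $|\tau+\beta|\le T/n$. We keep all later stages in the interior of this neighbourhood. Repeating the sweep with rapidly increasing $n$, and taking a Hausdorff limit, we obtain $F$.
\end{proof}

\begin{proposition}\label{necessity}
Let $0<\alpha<1$.
\begin{itemize}
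\item[(i)] If the inequality in {\rm(c)} holds for this $\alpha$, no rescaling limit has an $\alpha$-Nikodym set.
\item[(ii)] If {\rm(e)} fails, some rescaling limit has an $\alpha$-Nikodym set.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $O\subset U\times\RR$ be open, and put $O_n=\{(t,h_n(t)+\rho_ny):(t,y)\in O\}$. The sets $S$ containing some $g$ with $A\one_O(g)>\alpha$ form an open set $\mathcal O$. Hence
$$
\Lambda(\mathcal O)\le\liminf\rho_n^{-1}|\{\cM\one_{O_n}>\alpha\}|\le C|O|.
$$
It remains to note that a null set lies in open sets of arbitrarily small measure.

(ii) If the family focuses, choose $h_n,r_n$ for which the left side of (\ref{growth}) is at least $\rho_n=nr_n$. This gives a limit of mass $1$ carried by sets containing $0$, and we take $E=U\times\{0\}$.

If the family degenerates to lines, let $\eta\to0$. By compactness we obtain a plane $\Pi\subset\cT$ and a limit of mass $\theta$ carried by sets containing a segment of $\Pi$ of length $\theta$. These segments range in a compact set. So it suffices to find, for each segment, one null set $E$ such that every nearby segment of $\Pi$ contains some $g$ with $A\one_E(g)>\alpha$.

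Choose coordinates $g=g_0+a\phi_0+b\phi_1$ on $\Pi$ in which the given segment is $\{a=0,\ |b|\le2\}$. By (\ref{sublevel}), for small $\kappa$ the set $U_1=\{|\phi_1|\ge\kappa\}$ has measure greater than $\alpha$. Apply Lemma \ref{blind} with $T=\|\phi_0\|/\kappa$ and $F_0=[-1,1]\times\{0\}$, keeping $F$ in $\{|b|\le1\}$. All nearby segments meet $F$, and $E=\{(t,g(t)):t\in U_1,\ g\in F\}$ is null by Fubini's theorem.
\end{proof}

\subsubsection*{Estimates on tangencies}
We now show that among about $1/\delta$ curves, a typical point of a typical curve is not a point of $\delta$-tangency. For circles this requires a power saving over the exponent $3/2$ of \cite{ESZ}, \cite{Z}; for well-spaced circles such a saving is in \cite{MO}. As in \cite{ESZ}, \cite{Z}, we pass to jets. We iterate a one-scale inequality, as Guth does in \cite{G}, using its entropy form in the spirit of \cite{CC}. A related link between incidences and $L^p$-improving estimates appears in \cite{FOP}.

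We write $H$ for Shannon entropy and $[\cdot]$ for the integer part, taken coordinatewise. Polynomials are identified with their coefficient vectors. Let $\Gamma(\tau)\in\RR^j$ consist of the coefficients of degree less than $j$ of $\pm(s-\tau)^j$, with a fixed sign.

\begin{lemma}\label{onestep}
Let $V\in\ZZ^j$ and $T\in\{0,\dots,M-1\}$ be finitely valued random variables, and let $V^*=V-[M\Gamma(T/M)]$. Then
$$
H(V,T)\ge(j+1)\log M-C_j\big(1+2\log M-H(T|V)-H(T|V^*)\big).
$$
\end{lemma}

\begin{proof}
The curve $\Gamma$ is an invertible linear image of $(\tau,\dots,\tau^j)$. By van der Corput's lemma, the Fourier transform of its measure is $O((1+|\xi|)^{-1/j})$. Sobolev embedding then gives $q<2$ such that
$$
\int_0^1\!\!\int F_1(P)F_2(P-\Gamma(\tau))\,dP\,d\tau\le C\|F_1\|_q\|F_2\|_q.
$$
Apply this to sums of indicator functions of cubes of side $C/M$. For $f_1,f_2\geq0$ on $\ZZ^j$ we get
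$$
\sum_{v\in\ZZ^j}\sum_{a=0}^{M-1}f_1(v)f_2(v-[M\Gamma(a/M)])\le CM^{j+1-2j/q}\|f_1\|_q\|f_2\|_q.
$$
Let $f_1^q,f_2^q$ be the laws of $V,V^*$. Jensen's inequality gives
$$
H(V,T)-\tfrac1q\big(H(V)+H(V^*)\big)\le(j+1-2j/q)\log M+C.
$$
Now substitute $H(V)=H(V,T)-H(T|V)$ and $H(V^*)=H(V,T)-H(T|V^*)$, and divide by $1-2/q<0$.
\end{proof}

\begin{proposition}\label{tangencies}
There is $c_0=c_0(k)\in(0,1)$ such that the following holds for $\kappa>0$ and $\delta<\delta_0(k,\kappa)$. Let $h_1,\dots,h_n$, $n\le\delta^{-1-c_0}$, be functions on an interval $I=[0,a]$, $a\le1$, with $C^{k+1}$ norm at most $1$. Call two indices tangent at $t$ if the difference $g$ of the corresponding functions satisfies
$$
|g(t)|\le\delta,\qquad|g'(t)|\le\delta^{1/5},\qquad\max_{j\le k}|g^{(j)}(t)|\ge\kappa.
$$
Let $\cN(t)$ be the largest number of disjoint pairs tangent at $t$. Then $\int_I\cN\le\delta^{c_0}n$.
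\end{proposition}

\begin{proof}
Suppose that $\int\cN>\delta^{c_0}n$. Let $K$ be a large integer and $M=K^k$. In this proof $C$ and $O(\cdot)$ depend only on $k$, while $O_*(\cdot)$ may also depend on $K$ and $\kappa$.

For each $t$ choose, measurably, $\cN(t)$ disjoint ordered tangent pairs. To each of them associate numbers $\beta_1,\dots,\beta_k\in\{0\}\cup\pm(1+1/M)^{\ZZ}$ with
$$
|\beta_j|\le|g^{(j)}(t)|/j!,\qquad|g^{(j)}(t)/j!-\beta_j|\le|\beta_j|/M+\delta.
$$
Only $O_*(\log^k(1/\delta))$ vectors $\beta$ are needed. For one of them, the corresponding triples $(t,z_1,z_2)$ have measure at least $\delta^{2c_0}n$. We pick such a triple uniformly at random. Since the pairs are disjoint, $(t,z_i)$ has density at most $\delta^{-2c_0}/n$.

Put $\omega_l=\max_j|\beta_j|K^{-jl}$, and let $L$ be the last index with $\omega_L\ge\delta$. Then $K\le\omega_l/\omega_{l+1}\le M$, $\kappa/C\le\omega_0\le2$ and $L\log K\le\log(2/\delta)$. Let $I_l=[t_l,t_l+K^{-l})$ be the $K$-adic interval containing $t$. The density bound and $H(z_i)\le\log n$ give
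\begin{equation}\label{time}
H(I_L|z_i)\ge L\log K-2c_0\log(1/\delta).
\end{equation}
Call $l\in[0,L-k]$ \emph{pure of order $j$} if $K^{-(k+1)l}\le\omega_l/M$ and $|\beta_i|K^{-il}\le\omega_l/M$ for all $i\ne j$. In that case $\delta\le\omega_l/M$ and $\omega_{l+1}=K^{-j}\omega_l$. The ratio of two nonzero terms in the definition of $\omega_l$ is monotone in $l$ and changes by a factor of at least $K$ at each step. So all but $O_*(1)$ indices $l\le L$ are pure.

Let $P_i^l$ be the Taylor polynomial of degree $k$ at $0$ of $s\mapsto h_{z_i}(t_l+K^{-l}s)/\omega_l$. Expanding $g$ at $t$, we find $P_1^l-P_2^l=O_*(1)$ for all $l\le L$. If $l$ is pure of order $j$, then
\begin{equation}\label{pure}
P_1^l(s)-P_2^l(s)=\pm(s-\tau)^j+O(1/M),\qquad\tau=K^l(t-t_l),
\end{equation}
with the sign of $\beta_j$. Define $X_l=(I_l,[P_1^l])$ and $\cX_l=(X_0,\dots,X_l)$. For $i=1,2$, the entropy $H(X_l|I_l,z_i)$ is at most $C$ for pure $l$, and $O_*(1)$ otherwise. Set
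$$
d_l=\sum_{i=1}^2\big(\log K-H(I_{l+1}|z_i,\cX_l)\big)\ge0.
$$
The chain rule for $H(\cX_L|z_i)$ and (\ref{time}) yield
\begin{equation}\label{deficit}
\sum_{l<L}d_l\le4c_0\log(1/\delta)+CL+O_*(1).
\end{equation}

Fix $l$ pure of order $j$, and put $D_l=1+d_l+\dots+d_{l+k-1}$. We claim that
\begin{equation}\label{gain}
H(X_{l+1}|\cX_l)\ge\Big(1+\frac{j(j+1)}2\Big)\log K-CD_l.
\end{equation}
Let $T=[M\tau]$. Given $I_l$, it carries the same information as $I_{l+k}$. By the chain rule, $H(T|z_i,\cX_l)\ge\log M-D_l$. Write $[MP_1^l]=(V,V')$, where $V\in\ZZ^j$ consists of the coefficients of degree less than $j$, and put $\cY=(\cX_l,V')$.

The pair $(V,\cY)$ is a function of $(z_1,\cX_l)$. By (\ref{pure}), the pair $(V^*,\cY)$ takes at most $C$ values once $(z_2,\cX_l)$ is given. Thus $H(T|V,\cY)$ and $H(T|V^*,\cY)$ are both at least $\log M-CD_l$. Lemma \ref{onestep}, applied conditionally on $\cY$, gives
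$$
H(V,T|\cY)\ge(j+1)\log M-CD_l.
$$
Suppose now that $\cY$ and $X_{l+1}$ are given. Then $T$ has $M/K$ possible values. The coefficients of $P_1^l$ of degree at least $j$ are known up to $1/M$. For $i<j$, its $i$-th derivative at $K^l(t_{l+1}-t_l)$ is known up to $O(K^{i-j})$. This leaves at most $C\prod_{i<j}MK^{i-j}$ values for $V$. Hence
$$
H(V,T|\cY,X_{l+1})\le(j+1)\log M-\Big(1+\frac{j(j+1)}2\Big)\log K+C.
$$
The difference of the last two entropies is at most $H(X_{l+1}|\cY)\le H(X_{l+1}|\cX_l)$, which proves (\ref{gain}).

Finally we sum over the pure indices. We have $j\log K=\log(\omega_l/\omega_{l+1})$, and $j(j+1)/2\ge j+1$ if $j\ge2$. A pure index with $\omega_l>\delta^{1/5}\ge|\beta_1|$ has order at least $2$, and there are at least $\log(1/\delta)/(5k\log K)-O_*(1)$ such indices. Since $\cX_L$ is a function of $(I_L,z_1)$, its entropy is at most $L\log K+\log n$. From (\ref{deficit}) and (\ref{gain}) we obtain
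$$
\log n\ge\Big(1+\frac1{5k}-Cc_0-\frac C{\log K}\Big)\log\frac1\delta-O_*(1).
$$
If $K$ is large and $c_0$ is small in terms of $k$, this contradicts $n\le\delta^{-1-c_0}$ for small $\delta$.
\end{proof}

\section{$L^2$-estimates}

In this section $\cZ$ is a finite subset of $s^{-1}\cF$ for some $s>0$, and no constant depends on $s$. The function $f\in L^2$ is supported in $U\times\RR$ and satisfies $|f|\le1$. Its \emph{spectrum}, meaning the support of its Fourier transform in $y$, lies in $\{1/4\le|\eta|\le4\}$. For the moment we assume that
\begin{equation}\label{sparse}
\#(\cZ\cap B(h,D))\le2D^{1+c_0/2}\qquad(h\in\cZ,\ D\ge1).
\end{equation}

Fix an integer $K=K(m,k)$ with $K^{c_0}\ge10^{2m+6}$, and put $R_l=K^l$. Let $l_0$ be any sufficiently large integer, and let $L\ge l_0$ be the first index with $R_L\ge\diam\cZ$. Take nested grids of cubes of side $R_l$ in $\RR^N$, $l_0\le l\le L$, and translate them at random. The probability that $Jh$ lies within $R_l^{9/10}$ of the boundary of its cube of level $l$ is $O(R_l^{-1/10})$. We may therefore fix the translation so that this happens at no level for at least half of $\cZ$.

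The cubes of level $l$ divide these elements into \emph{clusters} of level $l$. Each cluster has at most $K^N$ children, and there are at most $C$ clusters of level $L$. We choose an element $h_B$ in each cluster $B$.

We next define a wave packet transform adapted to $B$. Let $\chi\in C_c^\infty(\RR\setminus\{0\})$ be even, with $0\le\chi\le1$ and $\chi=1$ for $1/4\le|\eta|\le4$. Put $\widehat\psi=|\eta|^{m/2}\chi$. Let $\phi$ be real, smooth and supported in the unit ball of $\RR^m$, with $\|\phi\|_2^2=(2\pi)^{-m}$. Fix a cube $U'$ with $U\Subset U'\Subset U^*$. For $B$ of level $l$, $\ell=R_l^{-1/2}$ and $\omega=(t,y,a)\in U'\times\RR\times\RR^m$, set
\begin{align*}
\Gamma_\omega(\tau)&=y+h_B(\tau)+a\cdot(\tau-t)/\ell,\\
\cW_Bf(\omega)&=\int\phi(\sigma)\,(\psi*_yf)\big(t+\ell\sigma,\Gamma_\omega(t+\ell\sigma)\big)\,d\sigma.
\end{align*}
By Plancherel's theorem in $y$ and then in $a$, $\cW_B$ is a contraction from $L^2(U^*\times\RR)$ to $L^2(d\omega)$, and it preserves the norm of $f$. Hence $\cW_B^*\cW_Bf=f$. Also $|\cW_Bf|\le C$.

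For $h\in B$ and $g=h-h_B$, put
$$
d(\omega,h)=\max\{|y-g(t)|,\,|a-\ell\nabla g(t)|\}.
$$
For $S\subset B$, let $E_B(S)$ be the set of $\omega$ with $d(\omega,h)\le10^l$ for some $h\in S$. The \emph{energy} of $B$ is
$$
\cE(B)=\int_{E_B(B)}|\cW_Bf|^2\,d\omega.
$$
The point of the next proof is that the energy is superadditive with constant exactly $1$, up to errors that are summable over the levels.

\begin{proposition}\label{energy}
Under the assumption \eqref{sparse},
$$
\sum_{B\text{ of level }l_0}\cE(B)\le C\min\{\|f\|_2^2,R_L\}+C2^{-l_0}\#\cZ.
$$
\end{proposition}

\begin{proof}
By (\ref{type}), every derivative of $g=h-h_B$ is $O(\ell^{-2})$. Thus, for $|\sigma|\le1$,
\begin{equation}\label{linear}
(\Gamma_\omega-h)(t+\ell\sigma)=(y-g(t))+(a-\ell\nabla g(t))\cdot\sigma+O(1),
\end{equation}
where the error has bounded derivatives of all orders.

We shall use the following elementary estimate. Let $\widehat\Psi\in C_c^\infty(\RR\setminus\{0\})$, let $b$ be a bump function on the unit ball, and let $d=\max\{|y_0|,|a_0|\}\ge1$. Suppose that on the support of $b$ one has $|E|,|\nabla E|\le3d/10$, and that the higher derivatives of $E$ are bounded. Then
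\begin{equation}\label{oscillation}
\int b(\sigma)\Psi(y_0+a_0\cdot\sigma+E(\sigma))\,d\sigma=O(d^{-n})\qquad\text{for every }n.
\end{equation}
Indeed, if $|a_0|\le d/2$, the argument of $\Psi$ has modulus at least $d/5$. Otherwise its gradient does, and we integrate by parts, using Schwartz primitives of $\Psi$.

Let $B$ have level $l>l_0$, let $B'$ be a child of $B$, and put $\ell'=R_{l-1}^{-1/2}$. The kernel of $\cW_{B'}\cW_B^*$ is
$$
(\ell')^{-m}\int\phi(\sigma)\,\phi\Big(\frac{t+\ell\sigma-t'}{\ell'}\Big)(\psi*\psi)\big((\Gamma_\omega-\Gamma_{\omega'})(t+\ell\sigma)\big)\,d\sigma,
$$
and it vanishes unless $|t-t'|\le2\ell'$. Let $\omega'\in E_{B'}(B')$, and choose $h\in B'$ with $d(\omega',h)\le10^{l-1}$. For $\omega\notin E_B(B')$ we have $d(\omega,h)>10^l$. By (\ref{linear}) for both clusters and (\ref{oscillation}), the kernel is then $O((\ell')^{-m}d(\omega,h)^{-n})$.

In the identity $\cW_{B'}f=\cW_{B'}\cW_B^*(\cW_Bf)$, split $\cW_Bf$ into its parts on and off $E_B(B')$. For the first part we use that $\cW_{B'}\cW_B^*$ is a contraction. The second contributes $O(10^{-nl})$ at each point of $E_{B'}(B')$, for every $n$. Both $E_{B'}(B')$ and $E_B(B')$ have measure at most $C10^{(m+1)l}\#B'$, and $\cW_Bf$ is bounded. It follows that
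$$
\cE(B')\le\int_{E_B(B')}|\cW_Bf|^2+C2^{-l}\#B'.
$$
Let $O_B$ be the set of points lying in $E_B(B')$ for two different children. Summing over the children, we obtain
\begin{equation}\label{children}
\sum_{B'}\cE(B')\le\cE(B)+C|O_B|+C2^{-l}\#B.
\end{equation}

To estimate $|O_B|$, fix $t$. Consider the pairs $h,h'$ from different children for which the $t$-sections of $E_B(\{h\})$ and $E_B(\{h'\})$ meet. Let $\cN_B(t)$ be the largest number of disjoint such pairs. Every such pair shares an element with a maximal disjoint collection, so
$$
|O_B|\le C10^{(m+1)l}\int_{U'}\cN_B(t)\,dt.
$$
For such a pair, $g=h-h'$ satisfies $|g(t)|\le2\cdot10^l$ and $|\nabla g(t)|\le2\cdot10^lR_l^{1/2}$. By the choice of the grids, $D\le\|g\|<2D$ for a dyadic $D\in[R_l^{4/5},CR_l]$. The pair lies in a ball $B(h_0,3D)$, where $h_0$ belongs to a fixed maximal $D$-separated subset of $B$. These balls have bounded overlap on $B$. Finally, (\ref{directions}) holds for the pair with some $e\in\Theta$.

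Fix $D,h_0,e$. We apply Proposition \ref{tangencies} to the functions $(h-h_0)/(CD)$, $h\in B\cap B(h_0,3D)$, on segments parallel to $e$, with $\delta=2\cdot10^l/D$. By the choice of $K$, for large $l$ we have
$$
\delta R_l^{1/2}\le\delta^{1/5},\qquad2(3D)^{1+c_0/2}\le\delta^{-1-c_0},
$$
so its hypotheses hold. Integrating over the segments and summing over $D,h_0,e$ gives
$$
|O_B|\le Cl\,10^{(m+1)l}(10^lR_l^{-4/5})^{c_0}\#B\le C2^{-l}\#B.
$$

We now iterate (\ref{children}) up to level $L$, where $\cE(B)\le\|f\|_2^2$. To see that also $\cE(B)\le CR_L$, split $f$ along the strip $|y-h_B(t)|\le CR_L$, with $C$ large. The inner part has squared norm $O(R_L)$. The transform of the outer part is $O(R_L^{-n})$ on $E_B(B)$, a set of measure $O(R_L^{m+1})$.
\end{proof}

The energy controls the averages. For $h$ in a cluster $B$ of level $l_0$, put $u_h(t,y)=\check\chi(y-h(t))$. Then $Af(h)=\langle f,u_h\rangle=\langle\cW_Bf,\cW_Bu_h\rangle$. By (\ref{linear}) and (\ref{oscillation}), $\cW_Bu_h$ decays rapidly in $d(\omega,h)$. Therefore
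\begin{equation}\label{recover}
|Af(h)|\le C\int_{E_B(B)}|\cW_Bf|\,(1+d(\omega,h))^{-m-3}\,d\omega+C10^{-l_0}.
\end{equation}
We can now drop the assumption (\ref{sparse}).

\begin{proposition}\label{large}
Let $p_1=2+2N\log_2K$. If $\cZ$ is $1$-separated and $|Af(h)|\ge\lambda$ for all $h\in\cZ$, then $\#\cZ\le C\lambda^{-p_1}\|f\|_2^2$.
\end{proposition}

\begin{proof}
We may assume $\lambda\le1$. Choose $l_0$ with $C_1\lambda^{-2}\le2^{l_0}<2C_1\lambda^{-2}$, where $C_1$ is large. The set $\cZ$ splits into $O(R_{l_0}^N)=O(\lambda^{2-p_1})$ sets that are $CR_{l_0}$-separated. It suffices to prove $\lambda^2\#\cZ\le C\|f\|_2^2$ for such a set.

Suppose first that (\ref{sparse}) holds. The clusters of level $l_0$ are singletons, and (\ref{recover}) gives $\cE(B)\ge c\lambda^2$ for each of them. The error term in Proposition \ref{energy} can be absorbed, and we get
\begin{equation}\label{bessel}
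\lambda^2\#\cZ\le C\min\{\|f\|_2^2,R_L\},
\end{equation}
with $C$ independent of $C_1$.

If (\ref{sparse}) fails, take a minimal subset $\cZ'$ such that $\#(\cZ'\cap B(h,D))>D^{1+c_0/2}$ for some $h\in\cZ'$ and $D\ge1$. By minimality, $\cZ'$ lies in this ball and satisfies (\ref{sparse}). It has at least two elements, so $D\ge R_{l_0}$. Now (\ref{bessel}) for $\cZ'$ gives $\lambda^2D^{c_0/2}\le C$. This is impossible for large $C_1$, since $D^{c_0/2}\ge2^{l_0}$.
\end{proof}

\section{$L^p$-boundedness}

We set $p_0=p_1$ if $m\ge2$, and $p_0=k+1$ if $m=1$. In both cases $p_0\ge k+1$. The following theorem of Zahl \cite[\S1.4]{Z} is needed only to obtain the explicit exponent for $m=1$.

\begin{theorem}\label{zahl}
Let $I$ be a compact interval. Let $\mathcal G\subset C^\infty(I)$ be bounded in every $C^l$ norm, and suppose that $\inf_t\sum_{i\le k}|g^{(i)}(t)|\ge c\|g\|_{C^k}$ for all differences $g$ of its elements. Let $\eps>0$, and let $\delta$ be small enough. If $F\subset\mathcal G$ has at most $r/\delta$ elements in each $C^k$ ball of radius $r\ge\delta$, then the $\delta$-neighbourhoods $h^\delta$ of the graphs satisfy
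$$
\Big\|\sum_{h\in F}\one_{h^\delta}\Big\|_{(k+1)/k}\le\delta^{-\eps}(\delta\#F)^{k/(k+1)}.
$$
\end{theorem}

Let $m=1$. Suppose that $B\subset s^{-1}\cF$ is $1$-separated, has diameter at most $R$, where $R\ge1$, and satisfies $\#(B\cap B(h,D))\le D$ for $h\in B$, $D\ge1$. Then, uniformly in $s$ and $B$,
\begin{equation}\label{kakeya}
\Big\|\sum_{h\in B}\one_{\{|y-h(t)|\le1\}}\Big\|_{L^{(k+1)/k}(U^*\times\RR)}\le C_\eps R^\eps(\#B)^{k/(k+1)}.
\end{equation}
Indeed, otherwise there would be sets $B_n$, with $R_n\ge2^n$, for which the best constants tend to infinity. Choose $h_n\in B_n$. The union of the sets $2^{-n}+4^{-n}R_n^{-1}(B_n-h_n)$, $n$ large, is an admissible $\mathcal G$. Theorem \ref{zahl}, with $\eps/3$ and $\delta=c4^{-n}/R_n$, gives a contradiction.

\begin{proposition}\label{trace}
Let $p>p_0$ and $0<\theta\le1$. Let $\mu$ be a measure on an $s$-separated set $\cZ\subset\cF$ such that
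$$
\mu(\{h\})\le\theta s,\qquad\mu(B(h,D))\le D\qquad(h\in\cZ,\ D\ge s).
$$
If $f$ has spectrum in $\{1/2\le s|\eta|\le2\}$, then $\|Af\|_{L^p(\mu)}\le C\theta^\eps\|f\|_p$, where $C$ and $\eps$ depend on $p$.
\end{proposition}

\begin{proof}
By a vertical dilation we take $s=1$. Let $\Delta$ be a smooth multiplier in $y$, equal to $1$ on the given annulus and supported in $\{1/4\le|\eta|\le4\}$. The operator $A\Delta$ is bounded on $L^\infty$. Proposition \ref{large}, applied to $c\Delta\one_E$, shows that it is of restricted weak type $(p_1,p_1)$ for the counting measure. Hence its norm from $L^p$ to $L^p(\mu)$ is $O(\theta^{1/p})$ for $p>p_1$. This settles the case $m\ge2$.

Let $m=1$ and $q=k+1$. By interpolation, it is enough to prove
\begin{equation}\label{weak}
\mu(\cZ)\le C_\eps\lambda^{-q-\eps}\|f\|_2^2\qquad\text{for every }\eps>0,
\end{equation}
when $f$ is as in Section 4 and $|Af|\ge\lambda$ on $\cZ$. Take a maximal $\cZ'\subset\cZ$ with $\#(\cZ'\cap B(h,D))\le D$ for all $h\in\cZ$ and $D\ge1$. Every point of $\cZ$ lies in such a ball containing at least $D/2$ points of $\cZ'$. By Vitali's lemma, $\mu(\cZ)\le6\#\cZ'$.

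Apply the construction of Section 4 to $\cZ'$, with $10^{l_0}\ge C/\lambda$. Let $B$ be a cluster of level $l_0$, and put $F=\sum_{h\in B}(1+d(\cdot,h))^{-4}$. Both $\sup_aF$ and $\int F\,da$ are at most
$$
C\sum_{h\in B}(1+|y+h_B(t)-h(t)|)^{-3}.
$$
By (\ref{kakeya}), $\|F\|_{q'}\le C_\eps R_{l_0}^\eps(\#B)^{1/q'}$. We sum (\ref{recover}) over $B$, and use H\"older's inequality and $|\cW_Bf|\le C$. This gives $\lambda^q\#B\le C_\eps R_{l_0}^{q\eps}\cE(B)$. By Proposition \ref{energy},
$$
\lambda^q\#\cZ'\le C_\eps R_{l_0}^{q\eps}\big(\|f\|_2^2+2^{-l_0}\#\cZ'\big).
$$
Take $\eps$ so small that $K^{q\eps}\le\sqrt2$, and let $2^{l_0/2}$ be a large multiple of $\lambda^{-q}$. The last term is absorbed. Since $R_{l_0}\le C_\eps\lambda^{-2q\log_2K}$, we obtain (\ref{weak}).
\end{proof}

To sum over the frequencies we introduce thickened averages. For $Y\subset\cF$, put
\begin{align*}
A_rf(h)&=\frac1{2r}\int_{-r}^rA|f|(h+a)\,da,\\
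\cM_Yf(x)&=\sup\{A_rf(h):h\in Y,\ r>\dist(h,\cF_x)\}.
\end{align*}
If $\|h-h'\|\le br$, then
\begin{equation}\label{move}
A_rf(h)\le(1+b)A_{(1+b)r}f(h').
\end{equation}

\begin{lemma}\label{curves}
Assume \eqref{growth}. If $Y$ is subanalytic and $\dim Y\le1$, then $\cM_Y$ is bounded on $L^p$ for $p>k+1$.
\end{lemma}

\begin{proof}
It suffices to prove weak type bounds. When $Y$ is a point, they follow from (\ref{growth}) and $A_rf(h)\le(2r)^{-1/p}\|f\|_p$.

Now let $\Phi$ be a sheet defined on an interval $I$. By (\ref{move}), the terms with $r\ge|I|$ reduce to the case of a point. Let $f^*$ be the Hardy--Littlewood maximal function of $f$ in $y$, and put $F(u)=Af^*(\Phi(u))$. For almost every $u$ we have $\Phi'(u)\in\cT$ and $\|\Phi'(u)\|\ge c$. By (\ref{sublevel}), $\int_U|\Phi'(u)(t)|^{-1/(p-1)}dt\le C$. H\"older's inequality gives
$$
\int_IF^p\le C\int_U\int_If^*(t,\Phi(u)(t))^p\,|\Phi'(u)(t)|\,du\,dt\le C\|f\|_p^p,
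$$
because $u\mapsto\Phi(u)(t)$ is monotone on boundedly many pieces.

If $r<|I|$ and $A_rf(\Phi(u))>C\alpha$, then $F>\alpha$ on $I\cap[u-r,u+r]$, by (\ref{move}). Vitali's lemma selects disjoint such intervals, with centres $u_i$ and radii $r_i$, so that each $x$ at which one of these terms exceeds $C\alpha$ satisfies $\dist(\Phi(u_i),\cF_x)\le Cr_i$ for some $i$. By (\ref{growth}), these points $x$ have measure at most $C\sum r_i\le C|\{F>\alpha\}|$.
\end{proof}

\begin{proposition}\label{induction}
Assume {\rm(e)}. For every subanalytic $Y\subset\cF$ and every $p>p_0$, the operator $\cM_Y$ is bounded on $L^p$.
\end{proposition}

\begin{proof}
We argue by induction on $j=\dim Y$. By Lemma \ref{curves}, we may suppose that $j\ge2$ and that $Y=\Phi(\Omega)$ for a sheet $\Phi$. Let $\Omega'$ be given by Proposition \ref{decay}. The set $Y'=\overline Y\setminus\Phi(\Omega')$ has dimension less than $j$, so $\cM_{Y'}$ is bounded. It remains to estimate $A_rf(h)$ for $f\ge0$, $h=\Phi(u)$, $u\in\Omega'$ and $r>\dist(h,\cF_x)$.

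Let $s_0$ be the largest dyadic number less than $\dist(u,\partial\Omega')/6$. Following a segment from $u$ to $\partial\Omega'$, we see that $\dist(h,Y')\le Cs_0$. By (\ref{move}),
\begin{equation}\label{coarse}
A_{r'}f(h)\le C\cM_{Y'}f(x)\qquad\text{for }r'\ge\max\{r,s_0\}.
\end{equation}
We may thus assume $r<s_0$.

Choose an even Schwartz function $\varphi\ge\one_{[-1,1]}$ with spectrum in $[-1/2,1/2]$, and put $\varphi_r=r^{-1}\varphi(\cdot/r)$. Let $P_s$ be the multiplier $\zeta(s\eta)$, where $\zeta$ is smooth, equal to $1$ on $[-1/2,1/2]$ and supported in $[-1,1]$. Put $\Delta_s=P_{s/2}-P_s$. With convolutions in $y$ and $s$ dyadic,
$$
A_rf(h)\le|A(\varphi_r*P_{s_0}f)(h)|+\sum_{r<s\le s_0}|A(\varphi_r*\Delta_sf)(h)|.
$$
The first term is at most $C\sum_{i\ge0}2^{-i}A_{2^is_0}f(h)$, and (\ref{coarse}) applies. Since $r<s$, the term with index $s$ is at most $Cb_s(h)$, where
$$
b_s(h)=\int_\RR|A\Delta_sf(h+sa)|\,\frac{da}{(1+|a|)^2}.
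$$
To $s$ we associate the integer $i=[\log_2\min\{s/r,s_0/s\}]\ge0$. Each $i$ arises from at most two values of $s$, and
\begin{equation}\label{admissible}
Q(u,6\cdot2^is)\subset\Omega',\qquad\dist(\Phi(u),\cF_x)\le2^{-i}s.
\end{equation}
Let $F_{i,s}(x)$ be the supremum of $b_s(\Phi(u))$ over all $u$ satisfying (\ref{admissible}). We have shown that
\begin{equation}\label{splitting}
\cM_Yf\le C\cM_{Y'}f+C\sum_{i\ge0}\Big(\sum_sF_{i,s}^p\Big)^{1/p}.
\end{equation}

Fix $i$ and $s$, and divide $\RR^j$ into cubes $q$ of side $s$. Among the points of $q$ satisfying the first condition in (\ref{admissible}), if there are any, choose $u_q$ at which $b_s\circ\Phi$ is at least half its supremum. Let $X_q$ be the set whose measure is $\nu(u_q,2^{-i}s,s)$. Then $F_{i,s}\le2\max_qb_s(\Phi(u_q))\one_{X_q}$. Hence there are disjoint sets $X_q'\subset X_q$ such that
$$
\|F_{i,s}\|_p^p\le2^p\sum_q|X_q'|\,b_s(\Phi(u_q))^p.
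$$
Give mass $|X_q'|$ to $\Phi(u_q)$. By Proposition \ref{decay}, each mass is at most $C2^{-i\eps}s$. By (\ref{growth}) and disjointness, a ball of radius $D\ge s$ centred in $\cF$ has mass at most $CD$. The points $\Phi(u_q)$ split into boundedly many $s$-separated sets. Proposition \ref{trace}, applied to the vertical translates of $\Delta_sf$, and Minkowski's inequality now give
$$
\|F_{i,s}\|_p\le C2^{-i\eps}\|\Delta_sf\|_p.
$$
Since $p\ge2$, we have $\sum_s\|\Delta_sf\|_p^p\le C\|f\|_p^p$. The conclusion follows from (\ref{splitting}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (b) implies (a), and (a) implies the inequality in (c) for every $\alpha$. A Nikodym set is an $\alpha$-Nikodym set for some $\alpha>0$. So (a) also implies (d), by Proposition \ref{necessity}(i). By the two parts of that proposition, each of (c) and (d) implies (e).

Assume (e). For lower semicontinuous $f\ge0$, Fatou's lemma gives $\cM f\le\cM_\cF f$. The modulus of any Borel function in $L^p$ is dominated by such a function, of almost the same norm. Thus (b) follows from Proposition \ref{induction}.
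\end{proof}

\section{Final remarks}

\subsubsection*{Remark 1.}
Condition (e) can be checked without analysing the zeros of any curvature. As an illustration, consider the operator
$$
\sup_{v\in\RR^{n-1}}\int_0^1|f(x_1+t,x_2+v_2t^2+\dots+v_nt^n)|\,dt,
$$
whose boundedness is raised as a question in \cite{CGY}. By vertical dilation and localization we may take $|v|\le1$ and $x\in[0,1]^2$, with $[0,2]$ in place of $U$. The elements of $\cF_x$ are polynomials of degree at most $n$ with $h(x_1)=x_2$ and $h'(x_1)=0$. The first equation gives (\ref{growth}).

Suppose that the family degenerates to lines. The first equation also shows that the points $x$ in Definition \ref{obstructions} project to a set of $x_1$ of measure at least $\theta/2$. For these $x_1$, the unit direction $\phi\in\Pi$ of the segment satisfies $|\phi(x_1)|+|\phi'(x_1)|\le C\eta/\theta$. So the Wronskian of an orthonormal basis of $\Pi$ is $O(\eta/\theta)$ on that set. This is impossible for small $\eta$, because these Wronskians form a compact set of nonzero polynomials. The operator is therefore bounded for $p>n+1$.

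\subsubsection*{Remark 2.}
The theorem extends to kernels that are singular across the hypersurface, like the Riesz-type factor of the kernels in \cite{Se}, \cite{CCS}. Let $K$ be a Calder\'on--Zygmund kernel on the line, for instance $|y|^{-1+i\mu}$ with $\mu\ne0$, and let $a\in L^\infty(U)$. Then
$$
\sup_v\Big|\iint a(t)K\big(\gamma(x,v,t)-y\big)f(t,y)\,dy\,dt\Big|\le\|a\|_\infty\,\cM(K*_yf)(x).
$$
Under (e), the left side is thus bounded on $L^p$ for $p_0<p<\infty$. Kernels that are also singular in $t$ are not covered by this argument.

\subsubsection*{Remark 3.}
For $m=1$ the exponent $k+1$ cannot be lowered in terms of $k$ alone. The family $\gamma(x,t)=xt^k$, $x\in[0,1]$, satisfies (e), and the indicator functions of $[0,\ell]\times[0,\ell^k]$ show that $p\ge k+1$ is necessary. For $m\ge2$ our value of $p_0$ is large, and we have not tried to optimize it. We do not determine the critical exponent of an individual family. Nor do we treat submanifolds of higher codimension, such as curves in $\RR^3$.

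\end{document}
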